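\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{problem}{Problem}
\def\nin{\noindent}
\def\bsk{\bigskip}
\def\eps{\varepsilon}
\def\XX{\mathfrak X}
\def\YY{\mathfrak Y}
\def\PP{\mathfrak P}
\def\SP{\mathbf{SP}}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\car}{car}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\def\new{\mathsf{new}}
\def\erase{\mathsf{erase}}
\def\inc{\mathsf{inc}}
\def\jump{\mathsf{jump}}
\def\store{\mathsf{store}}

\title{First-order logic with equality has a finitely axiomatizable algebraization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct finitely many permutation-invariant operations on $\omega$-place relations with two properties. All cylindrifications, diagonal constants and transpositions are term definable from them, and the resulting representable algebras form a variety defined by finitely many equations. Representations are over full Cartesian spaces $U^\omega$, finite base sets are allowed, and equality is true equality. This gives a positive answer to the finitization problem of Henkin and Monk for logic with equality. Sain had solved the problem for logic without equality. As a consequence, first-order logic with equality has an extension by finitely many logical connectives that has a finite, strongly complete Hilbert calculus.

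The proof uses a register machine whose configuration space is determined by finitely many local laws. The elements of the base set are the data of the machine, and a back-and-forth argument identifies a space of its configurations with $U^\omega$.
\end{abstract}

\section{Introduction}\label{s:1}

Quantifying, equating and renaming variables are all operations on sets of assignments. For a set $U$, a relation $R\subseteq U^\omega$ and $i,j<\omega$, they are the {\it cylindrifications}, {\it diagonal constants} and {\it transpositions}
\begin{align*}
C_iR&=\{s\in U^\omega\mid s\text{ agrees outside $i$ with some member of }R\},\\
D_{ij}&=\{s\in U^\omega\mid s_i=s_j\},\\
P_{ij}R&=\{s\in U^\omega\mid s\circ[i,j]\in R\}.
\end{align*}
The same definitions make sense in finite dimensions. Stone's theorem describes the algebras of propositional logic by finitely many equations. The corresponding statement for first-order logic is false.

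\bsk
\nin{\bf Theorem A} (Monk \cite{Mo69}). {\it The equations valid for the Boolean operations, cylindrifications and diagonal constants have no finite axiom set in any finite dimension greater than $2$. In dimension $\omega$ they are not axiomatizable by finitely many schemes.}
\bsk

Adding familiar operations does not help. Johnson \cite{Jo} showed this for the transpositions in finite dimensions, and Bir\'o \cite{Bi} for first-order definable operations in general. Andr\'eka \cite{A} showed that the axioms need unboundedly many variables. Andr\'eka, N\'emeti and Tuza \cite{ANT} proved that in finite dimensions the transpositions bring infinitely many axioms of their own, in which they must occur together with cylindrifications and diagonal constants.

Monk \cite{Mo70} conjectured that no choice of fundamental operations leads to a finitely axiomatizable class of set algebras, while noting that the conjecture is hard to make precise. Henkin and Monk \cite[Problem 1]{HM} asked for an algebraic version of predicate logic whose representable algebras form a finitely based variety. This became known as the {\it finitization problem}.\footnote{For its history see \cite{Ma,N,SA13}.} The customary requirement on the operations is Tarski's criterion of being logical.

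A {\it logical operation} $f$ assigns to each set $U$ an operation $f^U$ on the power set ${\cal P}(U^\omega)$, in such a way that every bijection $U\to U'$ carries $f^U$ to $f^{U'}$. Given logical operations $f_1,\dots,f_m$, let
$$\PP(U)=\langle{\cal P}(U^\omega),\cup,-,f_1^U,\dots,f_m^U\rangle .$$
An algebra is {\it representable} if it belongs to $\SP\{\PP(U)\mid U\text{ is a set}\}$, that is, if it embeds into a product of such algebras.

\bsk
\nin{\bf Theorem B} (Sain \cite{Sa}; see also Sain and Gyuris \cite{SG}). {\it First-order logic without equality has an algebraization by finitely many logical operations in which the representable algebras form a finitely axiomatizable variety. First-order logic with equality has one in which the equational theory of the representable algebras is finitely axiomatizable.}
\bsk

The second half of Theorem B is not a representation theorem, and there is an obstacle to making it one. The natural way to reach infinitely many variables with finitely many operations is to use the shift
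$$\mathrm{Sh}\,R=\{s\mid (s_1,s_2,\dots)\in R\}.$$
If $R\subseteq D_{0i}$ for all $i$, then $R$ consists of constant sequences, so $R\subseteq\mathrm{Sh}\,R$. No finite set of these premises suffices, so the implication fails in an ultrapower. Hence, when the shift and the diagonal constants are term definable, the representable algebras do not even form an elementary class. Later positive results with equality give up Cartesian units and the commutativity of quantifiers \cite{SA15}, or work in non-well-founded set theories \cite{NS}. The following question remained.

\bsk
\nin{\bf Problem C} (the finitization problem with equality). Are there finitely many logical operations from which all $C_i$ and $D_{ij}$ are term definable, and for which the representable algebras form a finitely axiomatizable variety?
\bsk

A positive answer has been regarded as unlikely \cite{SA13}. We prove, in ZFC, that the answer is positive. In logical terms the result reads as follows; the definitions are in Section \ref{s:9}.

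\begin{theorem}\label{t:1}
There is a logic with finitely many connectives, all of them logical, in which the quantifiers $\exists v_i$, the equalities $v_i=v_j$ and the transpositions of variables are derived connectives, and which has a sound and strongly complete calculus with finitely many axiom schemes and rules.
\end{theorem}

Theorem \ref{t:1} follows from its algebraic form.

\begin{theorem}\label{t:2}
There are finitely many logical operations $f_1,\dots,f_m$, each a constant or a completely additive unary operation, with the following properties.

\medskip\nin{\bf (i)}\quad Each $C_i$, $D_{ij}$ and $P_{ij}$ is defined in $\PP(U)$ by a term that does not depend on $U$.

\medskip\nin{\bf (ii)}\quad There is a finite set of equations whose models are exactly the representable algebras.
\end{theorem}

We do not define the $f_i$ directly on $U^\omega$. For $|U|\ge2$ we construct a set $X(U)$ of machine configurations, an algebra $\XX(U)$ of finite type on its power set, and a set $Y(U)\subseteq U\times X(U)$. A relation is called programmable, roughly, if a term of $\XX(U)$ computes it. We deduce Theorem \ref{t:2} from the next result.

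\begin{theorem}\label{t:3}
{\bf (i)}\quad $\SP\{\XX(U)\mid |U|\ge2\}$ is a finitely axiomatizable variety.

\medskip\nin{\bf (ii)}\quad There are bijections $Y(U)\to U^\omega$, for $|U|\ge 2$, that commute with bijections of base sets and under which the relations defining $C_i$, $D_{ij}$ and $P_{ij}$ are programmable.
\end{theorem}

The operations obtained in this way meet the conditions of Problem C, but they are not simple to describe; see Problem \ref{pr:1}.

Section \ref{s:2} contains the construction. Part (ii) of Theorem \ref{t:3} is proved in Sections \ref{s:3} and \ref{s:4}, and part (i) in Sections \ref{s:5} and \ref{s:6}. Theorem \ref{t:2} is deduced in Section \ref{s:7}. Section \ref{s:8} discusses the ingredients and their origins, and Section \ref{s:9} gives the application to logic. Relations are composed like functions, from right to left, and $R[a]$ is the image of the set $a$ under $R$.

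\section{The construction of $\XX(U)$}\label{s:2}

Until Section \ref{s:7}, the set $U$ has at least two elements. We call them {\it letters}. A {\it pair} means an ordered pair of distinct letters, and $U^{(2)}$ is the set of pairs.

\bsk\nin{\bf Step 1.}\quad Let $S=\{0,1,2\}\times\omega$ be the set of {\it registers}, and write $o_n=(0,n)$. Let $T=\{0,1,2\}\times\mathbb Z$ be the {\it clock}. It consists of three {\it lines}, and we put $(j,n)+1=(j,n+1)$.

Consider the injections $g:S\to S$ that have {\it translation numbers} $n_0,n_1,n_2$, meaning that $g(r,n)=(r,n+n_r)$ for all large $n$. The bijective ones form Houghton's group $H$. Their translation numbers are the triples with sum $0$, and the members of $H$ with translation numbers $(0,0,0)$ are the finitary permutations. Let $\eps$ be the injection that takes $o_n$ to $o_{n+1}$ and fixes the other registers. For $h\in H$, let $h^+\in H$ fix $o_0$ and satisfy $h^+\eps=\eps h$. We write $h^{+k}$ for the $k$-fold iterate of this operation. Put
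$$\lambda(g)=(n_0-n_1,\ n_1-n_2,\ 2n_0+n_2),$$
and let $g$ act on $T$ by $g(j,n)=(j,n+\lambda_j(g))$. The linear map defining $\lambda$ has determinant $3$. So it is injective, and it is surjective modulo every power of $2$.

\begin{lemma}\label{l:1}
The group $H$ is finitely presented. For given $k$ and $j$, it is transitive on the tuples $(s_1,\dots,s_k,\tau)$, where the $s_i$ are distinct registers and $\tau$ is on line $j$. The stabilizer of such a tuple, with or without $\tau$, is finitely generated.
\end{lemma}

\begin{proof}
The first statement is due to Brown \cite[Section 5]{Br}. An element with translation numbers $(1,0,-1)$ advances each line by one, and finitary permutations fix $T$. This gives transitivity.

The stabilizer $G$ contains the finitary permutations of $S'=S-\{s_1,\dots,s_k\}$, and its quotient by them is a subgroup of $\mathbb Z^3$. Also, $G$ contains some $g$ with translation numbers $(1,1,-2)$ or $(-2,1,1)$. Such a $g$ has finitely many orbits on $S'$. Take a finite $E\subseteq S'$ that meets all of them and meets $gE$. The sets $g^nE$ cover $S'$, and consecutive ones overlap. So $g$ and the permutations of $E$ generate a group containing all finitary permutations of $S'$.
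\end{proof}

\nin{\bf Step 2.}\quad A {\it configuration} over $U$ consists of the following.
\begin{itemize}
\item A linear order $\Lambda$ of {\it positions}. It is $\omega$ followed by any number of copies of $\mathbb Z$, called {\it blocks}.
\item The contents of the registers. A register $s$ is empty, or it holds a pair and a {\it pointer} $p_s\in\Lambda$. Every block must contain a pointer.
\item A {\it tape}, with one cell for each position. A cell is empty or holds a pair.
\item Functions $\bit:(\Lambda\cup T)\times\Lambda\to\{0,1\}$ and $\flag:T\to\{0,1\}$.
\end{itemize}
We regard $\bit(\alpha,\beta)$ as the $\beta$th binary digit of $\alpha$. Let the carry $\car(\alpha,\beta)$ be $1$ if $\bit(\alpha,\beta)\ne\bit(\alpha+1,\beta)$, and $0$ otherwise. Call $\beta$ the {\it stop} of $\alpha$ if $\car(\alpha,\beta)=1$ and $\bit(\alpha,\beta)=0$. We require:
\begin{description}
\item[(B1)] $\car(\alpha,0)=1$ and $\car(\alpha,\beta+1)=\car(\alpha,\beta)\cdot\bit(\alpha,\beta)$.
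\item[(B2)] $\car(\alpha,\beta)\ge\car(\alpha,\beta')$ if $\beta\le\beta'$.
\item[(B3)] $\bit(\alpha,\beta)=0$ if $\alpha\in\Lambda$ and $\alpha\le\beta$.
\item[(B4)] If $\tau\in T$ has stop $\beta$, then $\flag(\tau)=1$ iff cell $\beta$ is nonempty.
\end{description}
By (B1) and (B2), each $\alpha$ has at most one stop. The {\it value} of $\alpha$ is the $2$-adic integer $\val(\alpha)=\sum_{n<\omega}\bit(\alpha,n)2^n$. Then $\val(\alpha+1)=\val(\alpha)+1$, and $\val(n)=n$ for $n<\omega$.

Let $X(U)$ be the set of configurations, taken up to isomorphism of their position orders.

\bsk\nin{\bf Step 3.}\quad The {\it moves} are the following partial functions on $X(U)$. Each $g\in H\cup\{\eps\}$ moves the content of each register $s$ to $gs$, and the digits and flag of each $\tau\in T$ to $g\tau$. The move $\eps$ leaves $o_0$ empty. In addition there are four kinds of {\it local moves}.
\begin{description}
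\item[$\erase_s$] applies if $p_s=0$, and empties $s$.
\item[$\inc_s$] applies if $s$ is nonempty, and adds $1$ to $p_s$.
\item[$\jump_{st}$] (for $s\ne t$) applies if $p_s=0$ and $t$ is nonempty, and sets $p_s$ to $p_t$.
\item[$\store_s$] applies if $s$ is nonempty and cell $p_s$ is empty. It copies the pair of $s$ into this cell, and sets to $1$ the flag of every $\tau$ with stop $p_s$.
\end{description}
All moves except $\erase_s$ are injective. For a pair $d$, let $\new_{s,d}$ put $d$, with pointer $0$, into the empty register $s$. Thus $\erase_s^{-1}$ is the union of the $\new_{s,d}$. A {\it component} is a class of the equivalence relation generated by the moves.

The {\it tests} are the following conditions: $s$ is empty; $p_s\le p_t$; the $i$th letter of $s$ equals the $j$th letter of $t$; $\bit(p_s,p_t)=1$; $\bit(\tau,p_s)=1$; $\flag(\tau)=1$. A test that refers to the pointer or a letter of an empty register is false.

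\bsk\nin{\bf Step 4.}\quad The group $H$ permutes the local moves and the tests by acting on their indices. By Lemma \ref{l:1} there are finitely many orbits; choose a representative of each. Let $\XX(U)$ be the Boolean algebra ${\cal P}(X(U))$ with the following extra operations. The representative tests are constants. The unary operations are the image and preimage operators of the representative local moves, of $\eps$, and of finitely many generators of $H$. All other tests and moves are then given by terms.

\section{Definable sets and admissible maps}\label{s:3}

We work with {\it points} $(\bar u,x)\in U^k\times X(U)$. The {\it position terms} are $n$ for $n<\omega$ and $p_s+n$ for $n\in\mathbb Z$. The {\it letter terms} name the coordinates $u_i$, the two letters of a register, and the two letters of the cell at a position term. A term may be undefined at a point. An {\it atomic condition} says that a term is defined, or that two letter terms are equal, or it has one of the forms
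$$\alpha\le\beta,\qquad \bit(\alpha,\beta)=1,\qquad\bit(\tau,\beta)=1,\qquad\flag(\tau)=1,$$
with position terms $\alpha,\beta$. The truth values of the atomic conditions and the values of the letter terms are the {\it readings} of a point.

A point is determined by its countably many readings. The requirements on configurations are conjunctions of conditions that each involve finitely many terms. So a system of readings belongs to a point as soon as each finite part of it does, up to renaming letters. In particular, propositional compactness applies to the atomic conditions.

A {\it definable set} is given, for all $U$ at once, by a Boolean combination of atomic conditions. We also allow finite disjoint unions of such sets, with varying $k$. The {\it rank} $\rk Z$ is the least number of distinct letters in a point of $Z$, over any $U$. The empty set has rank $\infty$.

The {\it admissible maps} are the partial injections obtained from the following ones by composition, inversion, restriction to definable sets, and finite unions with disjoint domains and disjoint ranges:
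\begin{description}
\item[(a)] the injective moves, acting on $x$;
\item[(b)] $(\bar u,a,b,x)\mapsto(\bar u,\new_{s,(a,b)}x)$;
\item[(c)] permutations of the coordinates $\bar u$;
\item[(d)] $(\bar u,x)\mapsto(\bar u,t(\bar u,x),x)$, for a letter term $t$.
\end{description}
Inspection of these maps and their inverses gives the following facts about every admissible $f$. Images and preimages of definable sets are definable. Each letter term at $f(z)$ is given by letter terms at $z$, on finitely many definable pieces. The points $z$ and $f(z)$ contain the same letters, and their configurations lie in the same component. Finally, $f$ commutes with bijections of base sets.

A {\it program} is a relation on $X(U)$ built, in the same way for all $U$, by finite unions and compositions from the moves, their converses, and restrictions of the identity to values of constant terms. Its image operator is a term operation of $\XX(U)$. Let $\pi=\eps^{-1}\erase_{o_0}$. Let $\rho_k$ be the partial function from $X(U)$ onto $U^k\times X(U)$ that takes $x$ to the first letters of $o_0,\dots,o_{k-1}$ followed by $\pi^kx$. A relation $R$ from $U^k\times X(U)$ to $U^l\times X(U)$ is {\it programmable} if $\rho_l^{-1}R\rho_k$ is a program. A set is programmable if the identity on it is.

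Let $\gamma_k\in H$ be the cycle that takes $o_0$ to $o_k$, and $o_{i+1}$ to $o_i$ for $i<k$. Thus $\gamma_k\eps$ inserts an empty register at $o_k$.

\begin{lemma}\label{l:2}
Definable sets, admissible maps and the projections that omit a coordinate $u_i$ are programmable.
\end{lemma}

\begin{proof}
Since the $\rho_k$ are onto, programmable relations are closed under composition, converse and finite union. The identity is programmable. Indeed, to change the second letter of $o_i$, insert a register with an arbitrary pair by $\pi^{-1}$, test that the two first letters agree, exchange the two registers, and apply $\pi$.

A local move on $x$ is simulated by the same move with its indices shifted by $\eps^k$. Likewise $h$ is simulated by $h^{+k}$, and $\eps$ by $\gamma_k\eps$. Coordinates are permuted by finitary permutations and omitted by $\pi$.

Each atomic condition on $X(U)$ defines the domain of a program, and hence the value of a constant term. The program inserts a few registers with arbitrary pairs, brings their pointers to the required positions by $\jump$ and $\inc^{\pm1}$, and applies a test. The tape can be read because $\store_s^{-1}$ applies exactly when cell $p_s$ holds the pair of $s$. As $\rho_k$-preimages of definable sets are definable, definable sets are programmable.

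Finally, (d) adds an arbitrary coordinate and then tests it, while (b) applies $\erase_s^{-1}$, tests, and omits two coordinates.
\end{proof}

The next lemma says that membership in a nonempty definable set can be secured by finitely many data, none of which involves a block.

\begin{lemma}\label{l:3}
Let $Z$ be definable, let $(\bar u,x)\in Z$, and let $U_0$ be a set of at least two letters containing those of this point. There are $N<\omega$ and $x'\in X(U_0)$ such that $x'$ has no blocks and only finitely many nonempty registers and cells, and the following holds. If a configuration $x''$ agrees with $x'$ in the registers $(r,n)$ with $n<N$, in the cells below $N$, and in $\val(j,0)$ modulo $2^N$ for $j<3$, then $(\bar u,x'')\in Z$.
\end{lemma}

\begin{proof}
The definition of $Z$ mentions finitely many registers, positions of $x$ and clock elements. We count the pointers of the mentioned registers as mentioned. Let $L$ range over the three lines and over the blocks $L_1<\dots<L_r$ that contain mentioned positions. Let $c_L$ be the element of $L$ with value $-1$ if there is one, and any element of $L$ otherwise. Every other $\alpha\in L$ has a finite stop, so $\car(\alpha,\beta)=0$ for all $\beta\notin\omega$.

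If $L$ is a block, then $\bit(\alpha,\beta)=0$ for all $\alpha,\beta\in L$. Indeed, $\bit(\alpha,\beta)$ is constant for $\alpha\le c_L$, so it is $0$ there by (B3). Applying this to $\beta-1$ and using (B1), we get $\car(c_L,\beta)=0$, which gives the claim for $\alpha>c_L$.

Choose $K$ so that the mentioned elements of each $L$ lie in $I_L=[c_L-K,c_L+K]$. Choose $M$ above all mentioned finite positions and all finite stops of elements of the $I_L$. Let $Q$ be the union of the intervals $[0,M),I_{L_1},\dots,I_{L_r}$. We choose natural numbers $c_L'$, first for $L_1,\dots,L_r$ in turn and then for the lines. We write $(c_L+n)'=c_L'+n$, and $n'=n$ for $n<M$.

Let $Q_L$ be the part of $Q$ below $L$, or all of $Q$ if $L$ is a line. For $\beta\in Q_L$, give $c_L'$ the digit $\bit(c_L,\beta)$ at place $\beta'$. Let $\beta_0$ be the last element of $Q_L$ with $\car(c_L,\beta_0)=1$. The digits prescribed below $\beta_0'$ are all $1$, by (B1) and (B2). Put $1$ in the remaining places below $\beta_0'$ too. If $\bit(c_L,\beta_0)=0$, then the stop of $c_L'$ is $\beta_0'$. Otherwise $\beta_0$ is the end of one of the intervals. In this case we place the stop of $c_L'$ in the gap that follows $\beta_0'$, using different places for the three lines. Finally, give $c_L'$ one very high digit $1$. This makes the gaps between the intervals long, and ensures $c_L'+K<2^{c_L'-K}$.

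Now $\alpha'\equiv\val(\alpha)$ modulo $2^M$ for $\alpha\in I_L$. Within $I_L$, a digit at a place beyond $M$ can change only in the passage from $c_L$ to $c_L+1$. The same holds for the primed numbers, and the changes at this passage correspond on $Q_L$. Hence $\bit(\alpha,\beta)$ is the digit of $\alpha'$ at $\beta'$ for $\alpha\in I_L$ and $\beta\in Q_L$. This also holds for $\alpha,\beta<M$. For all remaining $\alpha,\beta\in Q$ both digits are $0$.

Let $x'$ have positions $\omega$, the true binary digits, and the clock values $\tau'$. Copy the mentioned registers and the cells in $Q$ along $\beta\mapsto\beta'$. If $L$ is a line, the stop of $c_L'$ was placed in a gap, and $\flag(c_L)=1$, put a pair from $U_0$ in the cell at that stop. Leave everything else empty. Set the flags by (B4), and to $0$ where there is no stop.

Then $x'$ agrees with $x$ in all the mentioned readings, and each mentioned $\tau$ has a stop in $x'$. Any $N$ above these stops and above the mentioned positions and register numbers has the required property.
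\end{proof}

In particular, nonempty definable sets have finite rank. In the next two lemmas, $Z$ and $Z'$ are definable sets in which the first $\ell\ge0$ coordinates of every point are distinct letters, and all maps are required to preserve these $\ell$ coordinates.

\begin{lemma}\label{l:4}
If $Z'\neq\emptyset$ and $\rk Z\ge\max(2,\rk Z')$, then there is an admissible injection of $Z$ into $Z'$.
\end{lemma}

\begin{proof}
Let $m=\max(2,\rk Z')$. Apply Lemma \ref{l:3} to a point $(\bar u',x)$ of $Z'$ whose letters lie in an $m$-element set $U_0$, obtaining $N$ and $x'$. By compactness, $Z$ splits into finitely many definable pieces, on each of which some $m$ specified letter terms have distinct values. We take the first $\ell$ of these terms to be the first $\ell$ coordinates, and we rename $U_0$ by the $m$ values, matching these coordinates. Refine the pieces so that three things are constant on each: the equalities among the coordinates and the $m$ values, the set of empty cells below $N$, and the clock values modulo $2^N$.

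On the $i$th piece we apply one composite of the maps (a)--(d) and their inverses. First append the $m$ values as coordinates. Using $\eps$, (d), (b) and $\inc$, we can insert a register with any finite pointer and any pair of available letters. With such registers we clear the cells below $N$ by $\store^{-1}$, and then fill them as in $x'$ by $\store$. We also insert registers with the contents that $x'$ has in its nonempty registers, and one register with pointer $i$.

Next we append the remaining coordinates of $\bar u'$. We copy each unwanted coordinate, together with a different letter, into an inserted register. Then we remove the unwanted coordinates by (c) and the inverse of (d).

Last, we insert $n_r$ empty registers at the beginning of each ray $\{r\}\times\omega$, which is a composite of $\eps$ and members of $H$. Since $\lambda$ is surjective modulo $2^N$, large numbers $n_r$ can be chosen so that the clock values become those of $x'$ modulo $2^N$. A finitary permutation now makes the registers $(r,n)$ with $n<N$ agree with $x'$, and brings the register with pointer $i$ to $o_N$.

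The result lies in $Z'$. The pointer of $o_N$ keeps the images of the pieces disjoint.
\end{proof}

Apply Lemma \ref{l:4} with $\ell=0$ to the set of all $(\bar u,x)$ in which $\bar u$ consists of $m$ distinct letters. We obtain:
\begin{equation}\tag{$*$}
\text{\it A definable subset of $X(U)$ that is nonempty meets every component.}
\end{equation}

Write $Z\cong Z'$ if there is an admissible bijection between the two sets.

\begin{lemma}\label{l:5}
Under the hypotheses of Lemma \ref{l:4}, $Z'\sqcup Z\cong Z'$. Consequently, $Z\cong Z'$ whenever $2\le\rk Z=\rk Z'<\infty$.
\end{lemma}

\begin{proof}
Insert a register $o_0$ with pointer $0$ that holds two distinct letters of the point, chosen by letter terms on definable pieces. This gives $Z\cong R_0$, where $R_0$ is defined by $p_{o_0}=0$ and a condition $\varphi$ that does not mention $p_{o_0}$. Let $R$ be defined by $\varphi$ and the condition that $o_0$ is nonempty. Then $\inc_{o_0}$ maps $R$ onto $R-R_0$, so $R\cong R\sqcup Z$.

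A point of $R$ becomes a point of $R_0$ when we reset $p_{o_0}$ to $0$ and discard its former block if no pointer remains there. Hence $\rk R\ge\rk Z$. By Lemma \ref{l:4}, $Z'\cong R\sqcup C$ for some definable $C$. Therefore $Z'\sqcup Z\cong R\sqcup Z\sqcup C\cong Z'$. The last assertion follows by symmetry.
\end{proof}

\section{Coordinates}\label{s:4}

Let $Y=Y(U)$ be the definable set
$$Y=\{(u,x)\in U\times X(U)\mid \flag(j,0)=1\text{ for }j=0,1,2\}.$$
Suppose that $(u,x)\in Y$ contains only one letter. Then all registers and cells of $x$ are empty, so $\Lambda=\omega$. By (B4), the elements $(j,0)$ have no stop, so their values are $-1$. All other clock elements have stops, so their flags are $0$. Thus $x$ is one particular configuration $x_\emptyset$. The points $(u,x_\emptyset)$ will correspond to the constant sequences.

\begin{lemma}\label{l:6}
Given finitely many readings on $Y$, there are $k\ge1$ and an admissible bijection $\theta:Y\to U^k\times Y$ such that the $U^k$-part of $\theta(y)$ determines these readings of $y$.
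\end{lemma}

\begin{proof}
Include $u$ among the given letter terms. Partition $Y$ into nonempty definable sets $Z_0,\dots,Z_r$ according to the truth values of the given conditions, and according to which given terms are defined and which are equal. Let $Z_0$ contain the points $(u,x_\emptyset)$. On $Z_0$, the only given letter term that is defined is $u$. For $i\ge1$ we have $m_i=\rk Z_i\ge2$, and the given terms take a constant number $\ell_i\le m_i$ of distinct values at the points of $Z_i$.

For large $k$ there are distinct equality patterns $E_1,\dots,E_r\subseteq U^k$ such that the tuples in $E_i$ have exactly $m_i$ distinct entries. Then $E_i\times Y$ has rank $m_i$. Using (c) and (d), bring the $\ell_i$ distinct values to the front in $Z_i$, and bring $\ell_i$ distinct entries of the tuple to the front in $E_i\times Y$. Lemma \ref{l:5} gives $Z_i\cong E_i\times Y$ by a map that sends these values to these entries.

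Let $E_0$ be the rest of $U^k$. The map $(u,x)\mapsto(u,\dots,u,(u,x))$ embeds $Z_0$ into $E_0\times Y$. Its image contains all the one-letter points, so the complement of the image has rank at least $2$. Lemma \ref{l:5}, with $\ell=1$, gives $Z_0\cong E_0\times Y$ by a map that sends $u$ to the first coordinate. Let $\theta$ be the union of these $r+1$ bijections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}(ii)]
Enumerate the readings on $Y$. We construct admissible bijections $\theta_n:Y\to U^{k_n}\times Y$, with $k_0<k_1<\cdots$, such that the $U^{k_n}$-part determines the first $n$ readings. Let $\theta_0$ be the identity. The next reading of $\theta_n^{-1}(\bar u,y')$ is determined by $\bar u$ and finitely many readings of $y'$. Apply Lemma \ref{l:6} to these, and put $\theta_{n+1}=(\mathrm{id}\times\theta)\theta_n$.

The $U^{k_n}$-parts of the $\theta_n(y)$ extend one another. Let $\Phi(y)\in U^\omega$ be their union. The map $\Phi$ commutes with bijections of base sets. It is injective because $\Phi(y)$ determines all readings of $y$.

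Given $s\in U^\omega$, choose $y_n$ so that the $U^{k_n}$-part of $\theta_n(y_n)$ is an initial segment of $s$. Each reading of $y_n$ is eventually constant, and the limiting readings are those of some $y\in Y$. Each coordinate of $\Phi$ depends on finitely many readings, so $\Phi(y)=s$. Thus $\Phi$ is bijective.

By the construction, $\Phi\theta_n^{-1}(\bar u,y')$ is $\bar u$ followed by a sequence that depends only on $y'$. This sequence determines $y'$, since $\Phi$ is injective. So for $i,j<k_n$, changing the $i$th entry of a sequence, comparing its $i$th and $j$th entries, and exchanging these entries correspond to the same operations on $\bar u$. They are programmable by Lemma \ref{l:2}.
\end{proof}

\section{Machines}\label{s:5}

We now show that local information determines the components of $X(U)$.

A {\it step} is one of $\new_{s,d}$, $\inc_s$, $\jump_{st}$, $\store_s$, a transposition of two registers, or the inverse of one of these. {\it Local formulas} have variables for pairs, which may also occur as the subscript $d$ of a step. Their atomic formulas are the tests, the statements ``$s$ holds the pair $d$'', and equalities between letters of variables. They are closed under Boolean connectives, quantification over pairs, and the construction ``the step $f$ applies and its result satisfies $\varphi$''. A {\it law} is a statement that is true in every $X(U)$ and has one of the forms
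$$\text{$\varphi$ holds at $w$,}\qquad\text{if $\varphi$ holds at $w$, then $f_1\cdots f_nw=w$.}$$
Here $\varphi$ is a local formula, the $f_i$ are steps, and $w$ and the free variables are universally quantified. The clock elements mentioned in a law must lie in one set $\{\tau,\tau+1\}$.

A {\it machine over $U$} is a set $W$ with the following data, named as in $X(U)$. Each $w\in W$ has truth values for the tests, and a pair for each register that is nonempty at $w$. There are partial injections $\new_{s,d}$, $\inc_s$, $\jump_{st}$, $\store_s$ on $W$, an action of $H$, and an injection $\eps$ whose range is the set where $o_0$ is empty. We require:
\begin{description}
\item[(M1)] $\eps h=h^+\eps$ for $h\in H$. For $g\in H\cup\{\eps\}$, the tests and pairs with indices $g\bar\imath$ at $gw$ agree with those with indices $\bar\imath$ at $w$, and $gf_{\bar\imath}=f_{g\bar\imath}\,g$ for each step $f_{\bar\imath}$.
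\item[(M2)] All laws of length at most $C_0$ hold.
\end{description}
The proof below uses finitely many laws, up to renaming of indices, and $C_0$ is any bound on their lengths. We define $\erase_s$ on $W$ as the union of the $\new_{s,d}^{-1}$. Then $W$ has components, and ${\cal P}(W)$ is an algebra similar to $\XX(U)$. Clearly $X(U)$ is a machine. An ultraproduct of machines is a machine over the ultraproduct of their base sets.

\begin{prop}\label{p:1}
For each machine $W$ over $U$ there is a map $\kappa:W\to X(U)$ that takes every component of $W$ isomorphically onto a component of $X(U)$. The readings of $\kappa(w)$ are given by local formulas at $\eps^kw$, with $k$ and the formula depending only on the reading. If $W\subseteq X(U)$ is a component, then $\kappa$ is the inclusion.
\end{prop}

\begin{proof}
{\it Making room.} Add registers $(0,-n)$ for $n\ge1$. Extend $\eps$ to a permutation by $(0,n)\mapsto(0,n+1)$, and let $H$ fix the new registers. Every element of the group $\widehat H$ generated by $H$ and $\eps$ has the form $\eps^{-k}h\eps^l$, and it is trivial only if $k=l$ and $h=1$. Hence $\widehat H$ acts on the direct limit $\widehat W$ of $W$ along $\eps$. Its elements with $\lambda=0$ are the finitary permutations.

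By (M1), steps and tests with indices in the enlarged register set are defined on $\widehat W$, by applying a high power of $\eps$. They satisfy (M1) and (M2). Each point of $\widehat W$ has infinitely many empty registers, and $W$ consists of the points where all new registers are empty. So it suffices to prove the corresponding statement for $\widehat W$ and configurations with the enlarged register set.

\medskip
{\it Reading off a configuration.} Say that the cell at $p_r$ is empty if $\store_r$ applies. Say that it holds $d$ if $\store_{r'}^{-1}\jump_{r'r}\new_{r',d}$ applies, for an empty register $r'$. We use the following laws.
\begin{description}
\item[(L1)] $\new_{r,d}$ and $\inc_r$ commute with each step that does not mention $r$. So does $\jump_{rt}$, provided that the step does not change the register $t$.
\item[(L2)] $\jump_{rt}\,\inc_t=\inc_t\,\inc_r\,\jump_{rt}$.
\item[(L3)] $\jump_{rt}$ and $\jump_{rt'}$ agree where $p_t=p_{t'}$, and $\jump_{rt}$ is the identity where $p_r=p_t=0$.
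\item[(L4)] The pointers are linearly preordered. Each cell has exactly one content, and equal pointers give the same digits and the same cell content. The step $\new$ gives a least pointer, $\inc$ gives an immediate successor, and $\inc^{-1}$ applies unless the pointer is least. Conditions (B1)--(B4) hold when their positions are given by pointers.
\item[(L5)] Each step applies under the same conditions as in $X(U)$, and has the same effect on tests, pairs and cell contents.
\end{description}

Let $t$ be a nonempty register at $w$ or the symbol $*$, and let $n\in\mathbb Z$. For an empty register $r$, the {\it probe} in $r$ for $(t,n)$ is $\inc_r^n\jump_{rt}\new_{r,d}$, with the jump omitted if $t=*$. We call $(t,n)$ an {\it address} if the probe applies at $w$. Probes in different registers commute. By induction on $|n|$, two probes for $(t,n)$ both apply or both fail, and they produce equal pointers.

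Compare addresses by making probes and comparing the pointers. Let $\Lambda_w$ be the resulting linear order, with equivalent addresses identified. Read digits and cells with probes in the same way, let $p_t$ be $(t,0)$, and take pairs and flags from $w$. By (L4) this is a configuration $\kappa(w)$. It satisfies the same tests as $w$, and $\kappa$ commutes with $\widehat H$.

Moreover, {\it probes with the same $r$ and $d$ for equivalent addresses give the same point.} If two equivalent addresses have the same first entry, then they are equal. Otherwise let them be $(t,n)$ and $(t',n')$, with $t'\ne*$. Apply $\inc_{t'}^{\,n'-n}$. By (L2) this turns the second address into $(t',n)$, and it makes $p_{t'}$ equal to $p_t$, or to $0$ if $t=*$. Now the two probes agree by (L3). Undoing the increments by (L1) and (L2) proves the claim.

Next let $w'=fw$ for a step $f$. We identify $\Lambda_w$ with $\Lambda_{w'}$ as follows. An address whose first entry is $*$ or an unchanged register is kept. For $\inc_s$, the address $(s,n+1)$ at $w$ becomes $(s,n)$ at $w'$. A transposition renames addresses. For $\new_{s,d}$ and $\jump_{st}$, every position on either side has an address that does not involve $s$. By (L1), (L2) and (M1), $f$ commutes with making probes for corresponding positions in registers that $f$ does not mention. So (L5) gives $\kappa(fw)=f\kappa(w)$, each side being defined if the other is. Therefore $\kappa$ maps each component onto a component and respects all the structure. It remains to prove injectivity.

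\medskip
{\it Injectivity.} Let $w,w'$ lie in one component, with $\kappa(w)=\kappa(w')$. By (M1), $w'$ is reached from $w$ by a sequence of steps followed by some $g\in\widehat H$. Steps do not change the clock values, while $g$ subtracts $\lambda_j(g)$ from $\val(j,0)$. So $\lambda(g)=0$, and $g$ is a product of transpositions. Thus $w'$ is reached from $w$ by steps alone.

Along this path identify all position orders with one order $\Lambda$. The equality $\kappa(w)=\kappa(w')$ gives an automorphism of $(\Lambda,\le,\bit)$ that takes the registers and tape of $w$ to those of $w'$. It fixes the pointers of the registers not mentioned in the path, so it fixes all but finitely many blocks. As it preserves the order, it maps every block to itself. As it preserves values, it is the identity. Hence every register and every cell has the same content at the end of the path as at the beginning.

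Let $R$ be the set of registers mentioned in the path, and let $Q\subseteq\Lambda$ be the finite set of their pointers along the path. Choose distinct empty registers $r_q$, for $q\in Q$, and $r^*$, all outside $R$. At each point of the path make a probe in $r_q$ for the position $q$, for every $q\in Q$, using a fixed pair. By what was shown above, the resulting points are joined by the same steps.

For these points we define {\it assignments}. To {\it load} an empty register $s$ with $(d,q)$ is to apply $\jump_{sr_q}\new_{s,d}$, and to {\it unload} it is to apply the inverse. An assignment to $s\in R$ unloads its present content, if any, and loads the new one, if any. An assignment to a cell $q\in Q$ removes its present pair, if any, and stores the new one, if any. Each of these two actions is done by loading $r^*$, applying $\store_{r^*}^{\mp1}$, and unloading $r^*$.

An assignment is a composite of at most ten steps. Its form is determined by a local formula of bounded length, which mentions only the $r_q$ that it uses. Therefore the following statements, which are true in $X(U)$, amount to laws of bounded length.
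\begin{itemize}
\item Assignments to different registers or cells commute.
\item Of two successive assignments to the same register or cell, the first can be omitted.
\item Assigning the present content is the identity.
\item Each step of the path equals one assignment, or two in the case of a transposition.
\end{itemize}
So the probed path reduces to assignments of the final contents, and these are the initial contents. Hence its two ends coincide. They are obtained from $w$ and $w'$ by probes for the same addresses, and probes are injective. Thus $w=w'$.
\end{proof}

\section{Finite axiomatizability}\label{s:6}

Let ${\sf K}=\SP\{\XX(U)\mid |U|\ge2\}$. Proposition \ref{p:1} represents algebras on single components, and we need to represent them on the whole of $X(U)$.

\begin{lemma}\label{l:7}
${\cal P}(W)\in{\sf K}$ for every machine $W$, and ${\sf K}$ is closed under ultraproducts.
\end{lemma}

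\begin{proof}
The algebra of a machine is the product of the algebras of its components. So by Proposition \ref{p:1} we may assume that $W$ is a component of $X(U)$. Let $W^*$ and $U^*$ be the ultrapowers by a nonprincipal ultrafilter on $\omega$. Then ${\cal P}(W)$ has a natural homomorphism into the algebra of each component of $W^*$. It is injective for the component containing the diagonal copy of $W$.

Let $x\in X(U^*)$, and enumerate the atomic conditions. Either $U$ is finite and $U^*=U$, or $U$ is infinite and $U^*$ is uncountable. In both cases the countably many letters of $x$ can be renamed into $U$. So by $(*)$ there is $w_n\in W$ that agrees with $x$ on the first $n$ conditions. Let $w^*\in W^*$ be the class of $(w_n)_n$. Then $\kappa(w^*)$ and $x$ satisfy the same atomic conditions. They therefore differ by a bijection between their sets of letters, and this bijection extends to a permutation of $U^*$.

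Hence ${\cal P}(W)$ has a homomorphism into the algebra of every component of $X(U^*)$, and one of these can be taken injective. Together they embed ${\cal P}(W)$ into $\XX(U^*)$.

An ultraproduct of algebras $\XX(U_i)$ embeds into the algebra of the ultraproduct of the machines $X(U_i)$, so it lies in ${\sf K}$. Every ultraproduct of members of ${\sf K}$ embeds into a product of such ultraproducts.
\end{proof}

We define a finite set $\Sigma$ of equations, all valid in every $\XX(U)$. An identity between composites of moves is written as an equation between image operators.
\begin{description}
\item[(A1)] The Boolean axioms. The image and preimage operators of each basic move are conjugate, normal and additive. Each basic move $f$ is functional, that is, $f[f^{-1}[a]]\le a$. Each basic move other than $\erase$ is injective, that is, $f^{-1}[f[a]]\le a$.
\item[(A2)] The generators of $H$ are Boolean automorphisms that satisfy a finite set of defining relations of $H$.
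\item[(A3)] Each representative local move commutes with, and each representative test is fixed by, a finite generating set of the stabilizer of its indices.
\end{description}
These are finitely many equations, by Lemma \ref{l:1}. In a model of them $H$ acts, and all other local moves and tests are defined unambiguously by translating the representatives.
\begin{description}
\item[(A4)] The move $\eps$ is total, and its range is the test ``$o_0$ is empty''. For the generators $h$ we have $\eps h=h^+\eps$. For the representative local moves and tests we have $\eps f_{\bar\imath}^{\pm1}=f_{\eps\bar\imath}^{\pm1}\eps$ and $\eps^{-1}[\varphi_{\eps\bar\imath}]=\varphi_{\bar\imath}$.
\end{description}
Translating by $H$, we get these identities for all $h$ and all indices.
\begin{description}
\item[(A5)] Consider the equations of length at most $C$ that are valid in all $\XX(U)$, are written with Boolean operations, tests, transpositions, local moves and their converses, and mention no clock elements outside one set $\{\tau,\tau+1\}$. Take one equation from each $H$-orbit.
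\end{description}
Here an indexed symbol counts as one symbol, and variables are taken up to renaming. By Lemma \ref{l:1} there are finitely many orbits, and the representatives imply all these equations. The number $C$ is a bound on the lengths of the equations used in the next proof. It depends only on $C_0$.

\begin{proof}[Proof of Theorem \ref{t:3}(i)]
Let $A$ be a model of $\Sigma$. Every algebra embeds into an ultraproduct of its finitely generated subalgebras, so by Lemma \ref{l:7} we may assume that $A$ is countable. By the same lemma it suffices to find, for each $a_0\ne0$, a machine $W$ and a homomorphism $A\to{\cal P}(W)$ that does not send $a_0$ to $\emptyset$.

\medskip
{\it Adding spare registers.} Put $\iota(a)=\pi^{-1}[a]=\erase_{o_0}^{-1}[\eps[a]]$. By (A1), (A4) and (A5), $\iota$ is a Boolean embedding of $A$ into its relativization to $\iota(1)$. Let $A_k$ be the relativization of $A$ to $\iota^k(1)$. This element says that $o_0,\dots,o_{k-1}$ have pointer $0$. Let $B$ be the direct limit of
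$$A=A_0\xrightarrow{\ \iota\ }A_1\xrightarrow{\ \iota\ }A_2\xrightarrow{\ \iota\ }\cdots.$$

On $A_k$ interpret the local moves and tests with their indices shifted by $\eps^k$, interpret $h$ as $h^{+k}$, and interpret $\eps$ as $\gamma_k\eps$. These operations and their converses are compatible with $\iota$. For local moves, tests and $H$, this follows from (A4), because $\erase_{o_0}^{-1}$ commutes with the operations that do not involve $o_0$. For $\eps$ and $k=0$ we use in addition that $\gamma_1$ is the identity where $o_0$ and $o_1$ are empty. The general case then follows from $\gamma_{k+1}=\gamma_k^+\gamma_1$. So $B$ is an extension of $A$, and it satisfies the identities in (A1)--(A4).

For $n<k$, call $o_{k-1-n}$ the $n$th {\it spare register} of $A_k$. This numbering is compatible with $\iota$. Let ${\sf c}_n$ be the operator $\erase^{-1}\erase$ of the $n$th spare register, and let ${\sf d}_{nm}$ say that the spare registers $n$ and $m$ hold the same pair. By (A5), these operations make $B$ a cylindric algebra of dimension $\omega$. It is locally finite, since ${\sf c}_n$ fixes the elements of $A_k$ for $n\ge k$. The moves of $B$ do not involve the spare registers. So they commute with the ${\sf c}_n$, and with meets by the equalities between letters of spare registers.

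\medskip
{\it The machine.} Write ${\sf s}^n_mb={\sf c}_n({\sf d}_{nm}\cdot b)$ for $n\ne m$, and ${\sf s}^n_nb=b$. An ultrafilter $F$ of $B$ is {\it Henkin} if ${\sf c}_nb\in F$ implies ${\sf s}^n_mb\in F$ for some $m$. In a countable locally finite cylindric algebra of dimension $\omega$, every nonzero element belongs to a Henkin ultrafilter.\footnote{Apply the Rasiowa--Sikorski lemma to ${\sf c}_nb=\sum_m{\sf s}^n_mb$; see \cite[1.11.6]{HMT}.} Take a Henkin ultrafilter $F_0$ containing $a_0$.

Let $U$ be the set $\omega\times2$ of letters of spare registers, modulo the equalities that lie in $F_0$. The $n$th spare register gives a pair $d_n\in U^{(2)}$. Any two distinct letters can be put into a further spare register, by (A5). So by the Henkin property every pair is some $d_n$.

Let $W$ be the set of Henkin ultrafilters that contain the same equalities between letters of spare registers as $F_0$. A test holds at $F$ if it belongs to $F$. The register $s$ holds $d_n$ at $F$ if $F$ says that $s$ and the $n$th spare register have the same pair. By the Henkin property, each nonempty register holds exactly one pair. Define $\new_{s,d_n}$ as $\erase_s^{-1}$ followed by this test. By (A5) it is a partial injection, and on $W$ it depends only on $d_n$.

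Each partial injection $f$ of $B$ acts on the ultrafilters containing its domain, by $fF=\{b\mid f^{-1}[b]\in F\}$. The partial injections considered here, and their inverses, preserve $W$. Indeed, each of them commutes with ${\sf c}_l$ and ${\sf s}^l_m$ for all large $l$, and the bound index in ${\sf c}_nb$ can be renamed to such an $l$. Condition (M1) follows from the corresponding identities in $B$.

To verify (M2), translate each local formula $\varphi(d_{n_1},\dots,d_{n_r})$ into an element $\|\varphi\|$ of $B$. Use spare registers for its variables, the ${\sf c}_n$ for its quantifiers, and preimage operators for its steps. Induction on $\varphi$ shows that $\varphi$ holds at $F$ iff $\|\varphi\|\in F$. The quantifier case uses the Henkin property, together with the fact that ${\sf s}^n_m$ substitutes $d_m$ for $d_n$. A law becomes one of the equations
$$\|\varphi\|=1,\qquad \|\varphi\|\cdot b\le(f_1\cdots f_n)^{-1}[b].$$
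In $A_k$ these are valid equations of bounded length, relativized to the condition that the spare registers involved have pointer $0$. So they hold by (A5). The second one says that $f_1\cdots f_nF=F$ whenever $\|\varphi\|\in F$. Thus $W$ is a machine.

\medskip
{\it The homomorphism.} The map $a\mapsto\{F\in W\mid a\in F\}$ preserves the Boolean operations, the tests, and the images and preimages under the injective moves. For $a\in A$, (A5) gives
$$\erase_s[a]={\sf c}_n\new_{s,d_n}^{-1}[a],\qquad \erase_s^{-1}[a]={\sf c}_n\new_{s,d_n}[a]$$
in $B$. So by the Henkin property the map preserves these two operators as well. The image of $a_0$ contains $F_0$.
\end{proof}

\section{Passing to $U^\omega$}\label{s:7}

\begin{proof}[Proof of Theorem \ref{t:2}]
First let $|U|\ge2$, and write $X=X(U)$. We use two programmable partial surjections, $r$ from $X$ onto $Y$ and $q$ from $Y$ onto $X$. Let $r$ be the restriction of $\rho_1$ to $\rho_1^{-1}[Y]$. By Lemma \ref{l:4} there is an admissible injection of $U^{(2)}\times X$ into $Y$. Let $q$ be its inverse followed by the projection onto $X$.

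Let $\YY(U)$ be the Boolean algebra ${\cal P}(Y)$ with the following extra operations:
\begin{itemize}
\item $t^\sharp=q^{-1}[t]$, for each basic test $t$ of $\XX(U)$;
\item $t^\sharp(b)=q^{-1}[t(q[b])]$, where $t$ is the identity or a basic extra-Boolean unary operation of $\XX(U)$;
\item the image and preimage operators of $rq$.
\end{itemize}
Each of these is a programmable set or the image operator of a programmable relation.

Each of $\XX(U)$ and $\YY(U)$ can be recovered from the other by terms. For an algebra $B$ similar to $\YY(U)$, let $B^\sharp$ be the set of fixed points of $\mathrm{id}^\sharp$. Its operations are join, complement relative to $\mathrm{id}^\sharp(1)$, and the $t^\sharp$. Then $q^{-1}$ gives an isomorphism $\XX(U)\to\YY(U)^\sharp$.

Conversely, for $A\in{\sf K}$ let $A^\flat$ be the set of fixed points of a term for the program $r^{-1}r$. Give it the relativized Boolean operations and, for each basic relation $R$ of $\YY(U)$, a term for the program $r^{-1}Rr$. Constants are treated in the same way. Then $r^{-1}$ gives an isomorphism $\YY(U)\to\XX(U)^\flat$.

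Let $\Sigma'$ say that $\mathrm{id}^\sharp$ is idempotent, that $B^\sharp$ is closed under its operations and satisfies $\Sigma$, and that the preimage and image operators of $rq$ are mutually inverse isomorphisms between $B$ and $(B^\sharp)^\flat$. The fixed points of an idempotent term are its values, so $\Sigma'$ can be written as finitely many equations. They hold in every $\YY(U)$.

If $B$ satisfies $\Sigma'$, then $B^\sharp$ embeds into a product of algebras $\XX(U_i)$, by Theorem \ref{t:3}(i). The construction $\flat$ is given by terms, so it preserves embeddings and products. Hence $B\cong(B^\sharp)^\flat$ embeds into the product of the $\YY(U_i)$. Thus $\Sigma'$ axiomatizes $\SP\{\YY(U)\mid|U|\ge2\}$.

Let $R$ be any programmable relation on $Y$. Let $t$ be a term for $r^{-1}Rr$, and let $t^\sharp$ be its interpretation in $\YY(U)^\sharp$. Then
$$R[b]=(rq)\bigl[t^\sharp\bigl((rq)^{-1}[b]\bigr)\bigr],$$
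so the image operator of $R$ is a term operation of $\YY(U)$. Now transfer the operations of $\YY(U)$ to ${\cal P}(U^\omega)$ along the bijection of Theorem \ref{t:3}(ii). All our constructions commute with bijections of base sets, so the transferred operations are logical. The $C_i$, $D_{ij}$ and $P_{ij}$ are given by terms that do not depend on $U$.

It remains to include one-element base sets; the empty set gives only the trivial algebra. For $|U|=1$, let all the extra operations have the constant value $\emptyset$. Add a logical constant $e$ whose value is $U^\omega$ if $|U|=1$, and $\emptyset$ otherwise. Replace each term $t(b)$ found above for $C_i$ or $P_{ij}$ by $(t(b)-e)+b\cdot e$, and each term $t$ for $D_{ij}$ by $t+e$. This proves (i).

For (ii), take the Boolean axioms and the equations $\Sigma'$ relativized to $-e$. Add $f(b)=f(b-e)-e$ for each unary extra operation $f$, and $f\le-e$ for each extra constant $f$ other than $e$. These hold in every $\PP(U)$. A model of them is the direct product of its relativizations to $-e$ and to $e$. The first factor satisfies $\Sigma'$, so it is representable. The second is a Boolean algebra in which $e=1$ and the other extra operations are zero. By Stone's theorem it embeds into a power of $\PP(U)$ with $|U|=1$.
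\end{proof}

\section{On the construction}\label{s:8}

The argument about the shift in Section \ref{s:1} shows what has to be avoided. A sequence of moves must not return to a point with the same readings while it displaces information that lies far away. The clock prevents this for the registers, because its $2$-adic values record every net translation. The digits of the positions do the same for the pointers.

The other features serve the identification with $U^\omega$. The space $U^\omega$ has only one point over each single letter, whereas the clock has continuum many states. Condition (B4) repairs this: a flagged clock element with a stop forces two distinct letters onto the tape. Pointers can be advanced from $0$ without moving the clock, and this gives the absorption in Lemma \ref{l:5}. With it, the information in the clock can be coded into equality patterns of letters.

Several ideas come from earlier work. Producing infinitely many dimensions from a finitely presented system of transformations, and using a non-surjective transformation to obtain spare dimensions for a Henkin argument, is the method of Sain \cite{Sa,SG}. It continues the semigroup approach of Craig and Thompson; see \cite{Ma,N}. The reduction to finitely many equations through finitely many orbits and finitely generated stabilizers follows the finite presentations of permutational wreath products \cite{Co}. Keeping time with binary counters is familiar from aperiodic tilings. Lemmas \ref{l:4} and \ref{l:5} are modelled on the comparison of projections in purely infinite $C^*$-algebras \cite{Cu}. The transfer in Section \ref{s:7} is of the kind studied by McKenzie \cite{McK}.

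The moves on $X(U)$ are explicit. Their meaning on $U^\omega$, however, depends on the infinitely many choices made in Section \ref{s:4}.

\begin{problem}\label{pr:1}
Can the operations in Theorem \ref{t:2} be chosen to have a short direct description on sequences? For example, can they be given by relations that are recognized by automata which store finitely many letters and compare them for equality?
\end{problem}

\section{A finite proof system for logic with equality}\label{s:9}

Let $f_1,\dots,f_m$ be as in Theorem \ref{t:2}. Formulas are built from any set of $\omega$-place relation symbols by the connectives $\lor,\neg,f_1,\dots,f_m$. A {\it model} is a nonempty set $U$ together with a subset of $U^\omega$ for each relation symbol. The meaning of a formula is its value in $\PP(U)$, and the formula is {\it true} if this value is $U^\omega$. We write $\Gamma\models\varphi$ if $\varphi$ is true in every model in which all members of $\Gamma$ are true. A calculus is {\it strongly complete} if it derives $\varphi$ from $\Gamma$ whenever $\Gamma\models\varphi$, for arbitrary sets $\Gamma$.

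\begin{proof}[Proof of Theorem \ref{t:1}]
By Theorem \ref{t:2}(i), the quantifiers, equalities and transpositions are derived connectives with their usual meanings.

Take a finite set of axiom schemes for propositional logic. Add the scheme $\sigma\leftrightarrow\sigma'$ for each equation $\sigma=\sigma'$ in the finite set given by Theorem \ref{t:2}(ii). The rules are detachment and, for each unary $f_i$, the rule that infers $f_i\varphi\leftrightarrow f_i\psi$ from $\varphi\leftrightarrow\psi$. This calculus is sound.

Suppose that $\varphi$ is not derivable from $\Gamma$. Derivable equivalence from $\Gamma$ is a congruence of the formula algebra, and the quotient satisfies the equations. In the quotient the members of $\Gamma$ have value $1$, and $\varphi$ does not. By Theorem \ref{t:2}(ii), the quotient has a homomorphism into some $\PP(U)$ that does not take $\varphi$ to $U^\omega$. The images of the relation symbols form a model of $\Gamma$ in which $\varphi$ is not true.
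\end{proof}

In particular, every equation valid for cylindrifications, diagonal constants and transpositions in dimension $\omega$ follows from one finite set of equations, once these operations are replaced by their defining terms.

\end{document}
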